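\documentclass[a4paper,12pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\K{\mathbb K}
\def\P{\mathbb P}
\def\O{\mathcal O}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Cond}{Cond}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Surfaces below the line $K^2=6\chi$]
{Surfaces below the line $K^2=6\chi$, correspondences and covers of bounded degree}
\author{Claude}
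\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for minimal complex surfaces of general type with $K^2\le(6-\varepsilon)\chi$. Either curves of bounded degree account for a definite proportion of the canonical class, or the surface is a highly ramified rational cover of another surface, of degree at most $2^{O(1/\varepsilon)}$. The constant $6$ is optimal. For surfaces of Picard number one, the second alternative holds outside finitely many families. The main step is a finiteness theorem for the equivalence relation generated by a self-correspondence with big fixed divisor.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Geography of surfaces of small slope}
Let $S$ be a minimal complex surface of general type, and put $\chi=\chi(\O_S)$. A central problem in the geography of surfaces is to describe $S$ when the slope $K_S^2/\chi$ is small. Surfaces on the Noether line, of slope $2$, are double covers of rational surfaces \cite{Hor}. Almost all canonical surfaces on the Castelnuovo line, of slope $3$, have a pencil of genus $3$ \cite{AK}. Reid's conjectures \cite{Rei} predict pencils of small genus below slope $4$. Enokizono \cite{Eno} relates these lines to slope inequalities for general fibered surfaces, and ends by asking which geometric conditions lead to inequalities of slope $5$.

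More is known for irregular surfaces:
\begin{itemize}
\item (Pardini \cite{Par}) $K_S^2\ge4\chi$ if the Albanese map is generically finite.
\item (Du--Ling \cite{DL}) $K_S^2\ge6\chi$ if the Albanese map is birational onto its image.
\end{itemize}
The second inequality was conjectured by Reid, and earlier results towards it are in \cite{MP} and \cite{BPS}. These proofs depend on the Albanese map or on holomorphic $1$-forms. For regular surfaces without a given fibration, we know of no structure theorem in the literature covering the range $4\chi\le K_S^2<6\chi$.

In this paper we treat all slopes less than $6$, with no assumption on the irregularity, the fundamental group or the canonical map.

\subsection{Covers of bounded degree}
Let $X$ be the canonical model of $S$. The \emph{degree} of a curve $C$ is its intersection number with the canonical class.

\begin{definition}
The \emph{canonical length} $\ell(S)$ is the supremum of $\sum a_i$ over all numerical equivalences $K_X\equiv\sum a_iC_i$, where the $C_i\subset X$ are integral curves and the $a_i\ge0$ are real numbers.
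\end{definition}

If every curve on $X$ has degree at least $n$, then $\ell(S)\le K_S^2/n$. If $S$ has a fibration of genus $g$ with fiber $F$, then $K_S-aF$ is big for $0\le a<K_S^2/(4g-4)$, and so $\ell(S)\ge K_S^2/(4g-4)$. The main theorem is the following.

\begin{theorem}\label{main}
Let $0<\varepsilon\le1$ and $t=\lceil60/\varepsilon\rceil$. There is a number $N$, depending only on $\varepsilon$, such that every minimal surface $S$ of general type with
$$
K_S^2\le(6-\varepsilon)\chi(\O_S)
$$
satisfies at least one of the following conditions.

\smallskip\noindent
$(\mathrm{i})$ $\ell(S)\ge K_S^2/N$.

\smallskip\noindent
$(\mathrm{ii})$ There is a dominant rational map $\pi\colon X\dashrightarrow T$ to a smooth projective surface such that $2\le\deg\pi\le2^{50t}$ and $tR_\pi-K_X$ is big, where $R_\pi$ is the ramification divisor of $\pi$.
\end{theorem}

In case (i), there is an expression $K_X\equiv\sum a_iC_i$ in which the coefficients of the curves of degree at most $4N$ add up to at least $K_S^2/(2N)$. This is a numerical substitute for a pencil of bounded genus. We do not prove that an actual pencil exists in this case (Question~\ref{question}).

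The theorem fails if $6-\varepsilon$ is replaced by $6$, whatever bounds are allowed for $N$ and $\deg\pi$ (Example~\ref{examples}).

\subsection{Correspondences with big fixed divisor}
If (i) fails, then $X$ has a polarization $H$ comparable to $K_X$ for which $H\cdot C\ge N$ for every curve $C$. We call it an \emph{$N$-polarization} (Definition~\ref{poldef}). A self-correspondence $Z\subset X\times X$ is \emph{$t$-big} if $t$ times its fixed divisor exceeds $p_1^*H+p_2^*H$ by a big class (Definition~\ref{bigdef}). Theorem~\ref{main} follows from two results.

\begin{theorem}[Theorem~\ref{existence}]
Under the hypothesis of Theorem~\ref{main}, if $X$ has an $N$-polarization with $N$ large in terms of $\varepsilon$, then $X$ has a $t$-big correspondence.
\end{theorem}

\begin{theorem}[Theorem~\ref{finiteness}]
Let $t\ge60$. If $X$ has an $N$-polarization with $N$ large in terms of $t$, then every $t$-big correspondence generates an equivalence relation whose generic class has at most $2^{50t}$ elements.
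\end{theorem}

The second result is the harder one, since the iterates of a correspondence usually grow exponentially. We show that each edge along a shortest path in the generic orbit makes its own contribution to the conductor at the end point. This forces the orbit to grow polynomially. A second use of the same estimate shows that an orbit of large diameter grows exponentially. Hence the diameter is bounded.

Several ingredients have precedents. The blow-up of the diagonal is also used in \cite{DL}. Section~\ref{sec:existence} is in the spirit of asymptotic cohomology \cite{Kur}. The graph in Section~\ref{sec:finiteness} is a version of Krishnamoorthy's generic graph of a correspondence of curves \cite{Kri}; see also \cite{Bel}, and \cite{LM} for self-correspondences of small degree. Differentiating a section to control its base locus is a standard technique, as in \cite{EKL}.

\subsection{Applications}
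When the Picard number is bounded, alternative (i) takes a more geometric form.

\begin{corollary}[Corollary~\ref{picard}]
Fix $0<\varepsilon\le1$ and $\rho\ge1$. A minimal surface of general type with $K_S^2\le(6-\varepsilon)\chi$ and Picard number at most $\rho$ either carries a non-zero nef effective divisor of bounded degree, or satisfies Theorem~\ref{main}~$(\mathrm{ii})$. If $\rho=1$, the latter holds outside finitely many families.
\end{corollary}

\subsection{Structure of the paper}
In Section~\ref{sec:diagonal} we construct the polarization and study linear systems vanishing along the diagonal. Sections~\ref{sec:existence} and \ref{sec:finiteness} prove the existence and finiteness theorems. Section~\ref{sec:covers} contains the proof of Theorem~\ref{main}, the applications and examples.

\section{Polarizations and the blow-up of the diagonal}
\label{sec:diagonal}

Throughout, $X$ is the canonical model of a minimal surface $S$ of general type over $\C$, and $K=K_X$. Thus $X$ has Du Val singularities, $|2K|\ne\emptyset$, and $5K$ is very ample \cite{Bom}. Curves and subvarieties are integral. We use Miyaoka's theorem \cite[Corollary~8.6]{Miy}: if $H$ is ample and $\Gamma\in|mH|$ is general with $m$ sufficiently large and divisible, then $\Omega_X|_\Gamma$ is nef.

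\subsection{Polarizations}

\begin{definition}\label{poldef}
Let $N\ge2$. An \emph{$N$-polarization} is a $\Q$-divisor $H$ on $X$ such that $H-K$ is ample, $K\cdot H\le2K^2$, and $H\cdot C\ge N$ for every curve $C\subset X$.
\end{definition}

\begin{lemma}\label{polexists}
If $\ell(S)<K^2/N$, then $X$ has an $N$-polarization.
\end{lemma}

\begin{proof}
Let $\mathcal C\subset N^1(X)_{\mathbb R}$ be the convex set of classes $\sum a_iC_i$ with $a_i\ge0$ and $\sum a_i\ge1$. Choose $\ell(S)<\ell''<\ell'<K^2/N$. The class $K/\ell'$ is not in the closure of $\mathcal C$. Otherwise $K/\ell''$ would be the sum of an element of $\mathcal C$ and an ample class, which gives $\ell(S)\ge\ell''$.

Hence there are a class $H'$ and a number $c$ with $H'\cdot\alpha\ge c>H'\cdot K/\ell'$ for all $\alpha\in\mathcal C$. Since $\mathcal C$ contains all large multiples of each curve, $H'$ is nef, and so $c>0$. Rescale so that $c=K^2/\ell'$. Then $H'\cdot C>N$ for every curve $C$, and $H'\cdot K<K^2$. After adding a small ample class we may assume that $H'$ is ample and rational. Put $H=K+H'$.
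\end{proof}

Until the end of Section~\ref{sec:finiteness}, we fix an $N$-polarization $H$ and put $\kappa=H^2$. The notation $N\gg0$ means that $N$ exceeds a bound depending only on the numerical parameters of the statement, and never on $X$. The Hodge index theorem and $|2K|\ne\emptyset$ give
\begin{equation}\label{compare}
K^2\le K\cdot H\le\kappa\le4K^2,\qquad \kappa\ge N/2.
\end{equation}
Moreover $4K-H$ is big, because its square and its degree are positive.

\begin{lemma}\label{seshadri}
For every curve $C\subset X$ and every $x\in C$, we have $\mult_xC\le4N^{-1/2}H\cdot C$.
\end{lemma}

\begin{proof}
Put $\mu=\mult_xC$ and $d=H\cdot C\ge N$. We may assume that $\mu\ge2$. The strict transform $\widetilde C\subset S$ satisfies $-K\cdot C-2\le\widetilde C^2\le C^2$. If $x$ is a smooth point of $X$, then $\mu(\mu-1)\le2p_a(\widetilde C)$. If $x$ is singular, its fundamental cycle $e$ satisfies $e^2=-2$ and $e\cdot\widetilde C=\mu$, whence $C^2-\widetilde C^2\ge\mu^2/2$. In both cases
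$$
\mu^2/2\le C^2+K\cdot C+2\le d^2/\kappa+d+2\le5d^2/N. \qedhere
$$
\end{proof}

\subsection{The blow-up of the diagonal}
Let $Y$ be the normalized blow-up of $X\times X$ along the diagonal $\Delta$, and let $E$ be its exceptional Cartier divisor. We write $p_1,p_2$ for the projections to $X$, and put
$$
A=p_1^*H+p_2^*H,\qquad L_k=A-kE,\qquad \xi=-E|_E.
$$
The fibers of $\P(\Omega_X)\to X$ have dimension at most two. Hence $E$ is integral, it is the only exceptional divisor, and it is finite and birational over $\P(\Omega_X)$. Since $X\times X$ has quotient singularities, $Y$ is $\Q$-factorial and $K_Y=p_1^*K+p_2^*K+E$. The divisor $\xi+10K$ is basepoint-free, because $5K$ is very ample.

\begin{lemma}\label{numbers}
We have $\xi\cdot H^2=\kappa$, $\xi^2\cdot H=K\cdot H$ and $\xi^3=2K^2-12\chi\le K^2$. Moreover,
$$
L_k^4=A^4-24k^2\kappa-8k^3K\cdot H+k^4(12\chi-2K^2).
$$
\end{lemma}

\begin{proof}
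The surface $X$ is a local complete intersection in a projective space $\P$. The conormal sequence exhibits $\P(\Omega_X)$ in $\P(\Omega_\P|_X)$ as the zero scheme, of the expected dimension $3$, of a section of a vector bundle. This gives the first two equalities and $\xi^3=c_1^2-c_2$, for the Chern numbers of the virtual tangent bundle. Here $c_1^2=K^2$, and $c_1^2+c_2=12\chi$ by Riemann--Roch \cite[Corollary~18.3.1]{Ful}. In particular $c_2=c_2(S)>0$. The last formula follows by integrating $\frac{d}{ds}L_s^4=-4(2H+s\xi)^3$.
\end{proof}

Put $b_k=2000k^4$. We regard $|mL_k|$ as a linear subsystem of $|mA|$ on $X\times X$, and write it as $G+\Lambda$, where $G$ is its fixed divisor there.

\begin{proposition}\label{baselocus}
Let $k\ge1$ be an integer and $N\gg0$. Then $L_k$ is big, and there is an $m>0$ with $mH$ Cartier for which the following hold. Here $Z$ ranges over the surfaces in $X\times X$ that dominate both factors.

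\smallskip\noindent
$(1)$ Every coefficient of $G$ is at most $m/2$, and $\mult_ZG\le m$ for every $Z$.

\smallskip\noindent
$(2)$ $\sum_Z(\mult_Z\Lambda)^2\,A^2\cdot Z\le m^2b_k\kappa$.
\end{proposition}

\begin{proof}
Let $m$ be sufficiently divisible. For $0\le j<km$, the difference $km(\xi+12H)-(2mH+j\xi)$ equals
$$
(km-j)(\xi+10K)+10jK+10km(H-K)+2(k-1)mH,
$$
and so it is basepoint-free on $E$. Therefore
$$
h^0(mA)-h^0(mL_k)\le\sum_{j<km}h^0(E,2mH+j\xi)\le km\,h^0(E,km(\xi+12H)).
$$
Since $(\xi+12H)^3\le469\kappa$, we get $\vol(L_k)\ge A^4-1876k^4\kappa$. This is positive for $N\gg0$, as $A^4=6\kappa^2\ge3N\kappa$.

The volume is the upper limit of the normalized moving self-intersection numbers \cite[Theorem~11.4.11]{Laz}. We can thus choose $m$ so that the free part $P$ of $|mL_k|$, on a resolution of its base locus, satisfies $P^4\ge m^4(A^4-b_k\kappa)$. Since $P$ and $A$ are nef and $mA-P$ is effective,
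\begin{equation}\label{moving}
m^4(A^4-b_k\kappa)\le m^2P^2\cdot A^2\le m^3P\cdot A^3=m^4A^4-m^3G\cdot A^3.
\end{equation}

(1) Let $G_1,G_2$ be the restrictions of $G$ to general fibers of the two projections. Then $G\cdot A^3=3\kappa H\cdot(G_1+G_2)$, so that $H\cdot(G_1+G_2)\le mb_k/3$. Every component of $G$ contributes to $G_1$ or $G_2$, and hence has coefficient at most $mb_k/(3N)$. By Lemma~\ref{seshadri}, we also have $\mult_ZG\le4mb_k/(3\sqrt N)$.

(2) Two general members $D_1,D_2$ of $\Lambda$ meet properly. The components of $D_1\cdot D_2$ outside the base locus have total $A$-degree $P^2\cdot A^2$. Each $Z$ in the base locus occurs with multiplicity at least $(\mult_Z\Lambda)^2$. Since $D_1\cdot D_2\cdot A^2\le mD_1\cdot A^3\le m^2A^4$, the claim follows from \eqref{moving}.
\end{proof}

\begin{lemma}\label{bigondivisors}
Let $t\ge1$ be an integer and $N\gg0$. Then $L_t|_V$ is big for every prime divisor $V\subset Y$.
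\end{lemma}

\begin{proof}
The class $L_s$ is ample for small $s>0$. It therefore suffices to show that $L_s|_V$ is pseudo-effective for some $s>t$. Apply Proposition~\ref{baselocus} with $k=2t+2$, and write a general member of $|mL_k|$ as $jV+\Theta'$ with $V\not\subset\Theta'$. If $V=E$, we may take $s=k+j/m$.

Let $V\ne E$, so that $\beta=j/m\le1/2$. We claim that $(V+2A+E)|_V$ is pseudo-effective. If $V$ is the pullback of a curve $C$ in one factor, this follows from $C^2\ge-K\cdot C-2\ge-2H\cdot C$. Otherwise $V$ dominates both factors, and so it is not uniruled. The canonical class of a resolution of $V$ is then pseudo-effective \cite{BDPP}. By adjunction and the effectivity of the different \cite[\S4.1]{Kol}, so is $(K_Y+V)|_V$. Since $A+E-K_Y$ is nef, the claim follows.

Consequently the restriction to $V$ of
$$
(1+2\beta)A-(k-\beta)E\equiv\tfrac1m\Theta'+\beta(V+2A+E)
$$
is pseudo-effective, and $(k-\beta)/(1+2\beta)>t$.
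\end{proof}

\section{Existence of correspondences}
\label{sec:existence}

\begin{definition}\label{bigdef}
A \emph{correspondence} is a surface $Z\subset X\times X$, different from $\Delta$, that dominates both factors. It is \emph{$t$-big} if $tE-A$ is big on the strict transform of $Z$ in $Y$.
\end{definition}

\begin{lemma}\label{devissage}
Let $L$ be a line bundle on a projective variety. Assume that $L$ is big on every subvariety of dimension at least $3$, and that $L^{-1}$ is big on no surface. Then $h^2(\mathcal F\otimes L^m)=o(m^n)$ for every $n\ge2$ and every coherent sheaf $\mathcal F$ with support of dimension at most $n$.
\end{lemma}

\begin{proof}
We use induction on $n$. After filtering $\mathcal F$, we may assume that it is torsion-free of rank one on a subvariety $V$ of dimension $n$.

If $n=2$, then $H^2(\mathcal F\otimes L^m)$ is dual to $H^0(\mathcal Hom(\mathcal F,\omega_V)\otimes L^{-m})$. This has dimension $o(m^2)$, because $L^{-1}|_V$ is not big.

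If $n\ge3$, a non-zero section of some $L^a|_V$ gives an injection $\mathcal F\otimes L^{-a}\to\mathcal F$ whose cokernel has dimension less than $n$. Hence $h^2(\mathcal F\otimes L^m)\le h^2(\mathcal F\otimes L^{m-a})+o(m^{n-1})$. Summing these inequalities proves the claim.
\end{proof}

\begin{theorem}\label{existence}
Let $0<\varepsilon\le1$, $t=\lceil60/\varepsilon\rceil$ and $N\gg0$. If $K^2\le(6-\varepsilon)\chi$, then there is a $t$-big correspondence.
\end{theorem}

\begin{proof}
Put $L=L_t$. We have $12\chi-2K^2\ge\varepsilon K^2/3$. Lemma~\ref{numbers} and \eqref{compare} give
$$
L^4-A^4\ge t^2K^2\left(\varepsilon t^2/3-16t-96\right)>0.
$$
For large divisible $m$ we have $h^0(mL)\le h^0(mA)$, and $h^4(mL)=h^0(K_Y-mL)=0$ because $L$ is big. By asymptotic Riemann--Roch, $h^2(mL)$ is therefore not $o(m^4)$. Lemmas~\ref{bigondivisors} and \ref{devissage} give a surface $Z\subset Y$ on which $-L$ is big. In particular, $L$ has negative degree on all but finitely many curves in $Z$.

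On the other hand, $L$ has positive degree on every curve contracted by $p_1$. This is clear for curves contracted in $X\times X$. For a curve dominating $\{x\}\times C$, it follows from $H\cdot C>t\mult_xC$, which holds by Lemma~\ref{seshadri}. The same applies to $p_2$, so $Z$ dominates both factors.

If $Z\subset E$, Miyaoka's theorem shows that $L|_E=2H+t\xi$ is positive on the curves of $Z$ over a general member of $|mH|$. This is impossible. Thus $Z$ is the strict transform of a $t$-big correspondence.
\end{proof}

\section{Finiteness of correspondences}
\label{sec:finiteness}

The aim of this section is the following theorem.

\begin{theorem}\label{finiteness}
Let $t\ge60$ be an integer and $N\gg0$. For every $t$-big correspondence $Z$, there is a dominant rational map $\pi\colon X\dashrightarrow T$ to a smooth projective surface such that $2\le\deg\pi\le2^{50t}$ and $\pi\circ p_1=\pi\circ p_2$ on $Z$.
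\end{theorem}

\subsection{The generic graph}
Let $\K$ be an algebraic closure of $\C(X)$. A \emph{generic point} is a $\C$-embedding $x\colon\C(X)\to\K$, and $x_0$ denotes the inclusion. The group $\Aut(\K/\C)$ acts transitively on generic points.

Any finite set of generic points is represented by generically finite morphisms $W\to X$, where $W$ is a smooth projective surface with $\C(W)\subset\K$. We enlarge $W$ whenever necessary. Unless otherwise stated, intersection numbers on $W$ are divided by the degree of $x_0\colon W\to X$. Put $H_x=x^*H$. By the Hodge index theorem,
\begin{equation}\label{hodge}
H_x\cdot H_y\ge(H_x^2\,H_y^2)^{1/2}.
\end{equation}

For a generic point $u$, let $Z_u\subset X\times X$ be the image of $(x_0,u)$, and let $d_1,d_2$ be its degrees over the two factors. The points $u'$ with $Z_{u'}=Z_u$ are the $d_1$ conjugates of $u$ over $x_0$. Hence
\begin{equation}\label{degrees}
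\frac{H_{x_0}^2}{H_u^2}=\frac{d_1}{d_2},\qquad
A^2\cdot Z_u=\sum_{u'\,:\,Z_{u'}=Z_u}(H_{x_0}+H_{u'})^2.
\end{equation}

Fix a $t$-big correspondence $Z$. We draw an edge $x\to y$ if the image of $(x,y)$ is $Z$ or its transpose, and $H_y^2\le H_x^2$. This directed graph is invariant under $\Aut(\K/\C)$. It has no loops, and each vertex has a finite, non-zero number of outgoing edges. Let $B(x,n)$ be the set of vertices reached from $x$ by a directed path of length at most $n$. We put $B(x,-1)=\emptyset$ and $B(n)=B(x_0,n)$. A path $y_0\to\dots\to y_r$ is a \emph{geodesic} if $y_r\notin B(y_0,r-1)$.

For $x\ne y$, let $R_{x,y}=\sum_vd_v(x,y)\,v$ be the pullback of $E$ by $(x,y)\colon W\to Y$. Here $v$ ranges over the prime divisors of $W$, which we identify with their valuations. By assumption,
\begin{equation}\label{edgebig}
tR_{x,y}-H_x-H_y\ \text{ is big for every edge }x\to y.
\end{equation}

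\begin{definition}
Let $F$ be a finite set of generic points and $u\notin F$. Let $I_F$ be the ideal of the reduced union of the graphs of the points of $F$ in $W\times X$. Let $c_v(u,F)$ be the order along $v$ of the restriction of $I_F$ to the graph of $u$. The \emph{conductor} is the divisor
$$
\Cond(u,F)=\sum_vc_v(u,F)\,v.
$$
\end{definition}

The conductor increases with $F$, and $\Cond(u,\{x\})=R_{x,u}$.

\subsection{Conductors and growth}
Put $k(n)=(5tn+2)\binom{n+2t}{2t}$. For fixed $t$, this is a polynomial in $n$.

\begin{lemma}\label{growthcriterion}
Let $n\ge1$ and $N\gg0$. Assume that for $1\le j\le n$ and every $u\in B(j)\setminus B(j-1)$,
\begin{equation}\label{hyp}
2t\Cond(u,B(j-1))\cdot H_u\ge\max\{2jH_u^2,\ (H_{x_0}+H_u)\cdot H_u\}.
\end{equation}
Then
\begin{equation}\label{growth}
\sum_{u\in B(n)}(H_{x_0}+H_u)^2\le b_{k(n)}\kappa.
\end{equation}
\end{lemma}

\begin{proof}
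Apply Proposition~\ref{baselocus} with $k=k(n)$, and take a general $\Theta\in G+\Lambda$. Put
$$
\mu_j=\frac1m\min_{u\in B(j)}\mult_{Z_u}\Theta,
$$
so that $\mu_0\ge k(n)$. We claim that
\begin{equation}\label{recursion}
\mu_{j-1}\le(1+2t/j)\mu_j+5t\qquad(1\le j\le n).
\end{equation}
We may assume that $\mu_j<\mu_{j-1}$. The minimum defining $\mu_j$ is then attained at some $u\notin B(j-1)$. Put $a=m\mu_j$, $b=m(\mu_{j-1}-\mu_j)$ and $D=\Cond(u,B(j-1))$.

Pull back $\Theta$ to $W\times X$ by $x_0\times\mathrm{id}$, and let $\theta$ be its equation. This map is \'etale at the generic point of each graph. Hence $\theta$ has order $a$ along the graph of $u$, and order at least $a+b$ along the graphs of the points of $B(j-1)$. Over $u^{-1}(X_{\mathrm{reg}})$, the leading term of $\theta$ along the graph of $u$ is a non-zero section
$$
s\in H^0\bigl(u^*\Sym^a\Omega_X\otimes\O(mH_{x_0}+mH_u)\bigr).
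$$
Its local coefficients are restrictions of derivatives of $\theta$ of order $a$ in the direction of $X$. These derivatives have order at least $b$ along the graphs of the points of $B(j-1)$.

For a reduced subscheme of pure codimension two in a smooth variety, the symbolic powers of its ideal satisfy $I^{(2i)}\subset I^i$ \cite[Theorem~A]{ELS}. The above derivatives thus belong to $I_{B(j-1)}^{\lfloor b/2\rfloor}$, and $s$ vanishes on $\lfloor b/2\rfloor D$.

Now restrict $s$ to $u^{-1}(\Gamma)$, where $\Gamma$ is a general curve as in Miyaoka's theorem. The bundle $\Omega_X^\vee\otimes\O(K)\cong\Omega_X$ is nef on $\Gamma$. So a line subsheaf of the pullback of $\Sym^a\Omega_X|_\Gamma$ has degree at most that of $au^*K$. We obtain
$$
\lfloor b/2\rfloor D\cdot H_u\le aH_u^2+m(H_{x_0}+H_u)\cdot H_u.
$$
By \eqref{hyp}, this gives $\lfloor b/2\rfloor\le at/j+2tm$, and \eqref{recursion} follows.

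Iterating \eqref{recursion}, we get $k(n)\le\binom{n+2t}{2t}(\mu_n+5tn)$, that is, $\mu_n\ge2$. By Proposition~\ref{baselocus}~(1), $\mult_{Z_u}\Lambda\ge m$ for all $u\in B(n)$. Now \eqref{growth} follows from Proposition~\ref{baselocus}~(2) and \eqref{degrees}.
\end{proof}

For $n=1$, the assumption \eqref{hyp} holds by \eqref{edgebig} and \eqref{hodge}. Hence
\begin{equation}\label{Zbounded}
A^2\cdot Z\le c\kappa,\qquad\text{where }c=b_{k(1)}\text{ depends only on }t.
\end{equation}
In particular, $Z$ has degree at most $c$ over each factor, and
\begin{equation}\label{edgedistance}
H_x\cdot H_y\le c\,(H_x^2\,H_y^2)^{1/2}\quad\text{for every edge }x\to y.
\end{equation}

\subsection{Conductors along geodesics}
The next proposition is the key point: the contributions of the edges of a geodesic add up.

\begin{proposition}\label{additive}
Let $n\ge1$ and $N\gg0$. Let $y_0\to\dots\to y_r$ be a geodesic. Let $z$ be a generic point that is joined to each $y_j$ by at most $n$ edges, traversed in either direction. Then
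$$
2t\Cond(y_r,B(y_0,r-1))\cdot H_z\ge\sum_{j=1}^r(H_{y_{j-1}}+H_{y_j})\cdot H_z.
$$
\end{proposition}

\begin{proof}
\textbf{Step 1.} We first blow up $X$ so that the divisors which matter are no longer contracted.

Let $W_j$ be a smooth model of the compositum of the images of $y_j$ and $z$ in $\K$, on which both are morphisms. Only finitely many curves of $W_j$ are contracted by $y_j$ and not by $z$. Through $y_j$, they define divisorial valuations of $\C(X)$. Choose a composite $\sigma\colon X'\to X$ of blow-ups of closed points such that $X'$ is smooth and all these valuations, for all $j$, are divisors on $X'$. After blowing up $W_j$ and enlarging $W$, we regard all generic points in question as morphisms to $X'$. By construction:
\begin{equation}\label{noncontracted}
\text{if }v\subset W\text{ satisfies }v\cdot H_z>0,\text{ then }y_j(v)\subset X'\text{ is a curve for all }j.
\end{equation}

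Let $e_i$ be the pullback to $X'$ of the exceptional Cartier divisor of the $i$-th blow-up, and put $e=\sum e_i$. The $e_i$ are orthogonal to each other and to $\sigma^*H$, and $e_i^2\in\{-1,-2\}$. We claim that
\begin{equation}\label{smallloss}
2t\,y_j^*e\cdot H_z\le H_{y_j}\cdot H_z.
\end{equation}
To see this, we use unnormalized intersection numbers on $W_j$. Consider the nef class $P=y_{j*}z^*H$ on $X'$, and put $\eta=P\cdot\sigma^*H$.

Both maps $W_j\to X$ have degree at most $c^n$. The quotient $H_x\cdot H_y/(H_x^2H_y^2)^{1/2}$ is the hyperbolic cosine of the distance from $H_x$ to $H_y$ in the projectivized positive cone. So \eqref{edgedistance}, the triangle inequality and $\cosh(a+b)\le2\cosh a\cosh b$ give $\eta\le(2c^2)^n\kappa$.

Each number $m_i=P\cdot e_i=H\cdot z_*y_j^*e_i$ is either zero or at least $N$. By the Hodge index theorem, $0\le P^2\le\eta^2/\kappa-\frac12\sum m_i^2$. Hence
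$$
P\cdot e=\sum m_i\le\frac1N\sum m_i^2\le\frac{2(2c^2)^n}{N}\,\eta.
$$
This proves \eqref{smallloss} for $N\gg0$.

\smallskip\noindent
\textbf{Step 2.} Let $d'_v$, $R'_{x,y}$ and $c'_v$ be defined as before, with $X'$ in place of $X$. Pulling back functions shows that $c_v\ge c'_v$. We claim that
\begin{equation}\label{hensel}
R'_{x,y}\ge R_{x,y}-y^*e.
\end{equation}
By induction it suffices to treat a single blow-up, at a point $p$, and a divisor $v$ with $y(v)=p$. Let $a_1,\dots,a_s$ be coordinates on an affine neighborhood of $p$ that vanish at $p$. Number them so that $\alpha=v(y^*a_1)$ is minimal. Then $\alpha$ is the coefficient of $v$ in $y^*e$.

If $d_v(x,y)\le\alpha$, there is nothing to prove. Otherwise $v(x^*a_1)=\alpha$, and both $x$ and $y$ send the generic point of $v$ to the chart with coordinates $a_1,a_2/a_1,\dots,a_s/a_1$. The two pullbacks of each of these coordinates differ by an element of valuation at least $d_v(x,y)-\alpha$. This proves \eqref{hensel}.

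Combining \eqref{edgebig}, \eqref{smallloss} and \eqref{hensel}, we obtain
\begin{equation}\label{edgerate}
2t\,R'_{y_{j-1},y_j}\cdot H_z\ge(H_{y_{j-1}}+H_{y_j})\cdot H_z.
\end{equation}

\smallskip\noindent
\textbf{Step 3.} Put $F_j=B(y_0,j)$, and fix $v$ with $v\cdot H_z>0$. We show that
\begin{equation}\label{step}
c'_v(y_j,F_{j-1})\ge c'_v(y_{j-1},F_{j-2})+d'_v(y_{j-1},y_j)\qquad(1\le j\le r).
\end{equation}
Let $O=\O_{W,v}$, and regard the points of $F_r$ as sections of $X'_O=X'\times\Spec O$.

The image of $(y_{j-1},y_j)$ is $Z$ or its transpose. Let $p\colon\overline Z\to X'$ be the normalization of the first factor in its function field, and let $q\colon\overline Z\dashrightarrow X'$ be the second projection. The finite map $p$ is flat, since $\overline Z$ is a normal surface and $X'$ is smooth. By \eqref{noncontracted}, the center $\zeta$ of $v$ on $\overline Z$ has codimension one. Hence $q$ is defined at $\zeta$, and $\O_{\overline Z,\zeta}$ is a discrete valuation ring. Let $s$ generate the ideal of the locus $\{p=q\}$ in this ring. Its pullback to $W$ has valuation $d'=d'_v(y_{j-1},y_j)$.

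Let $f$ be a germ of $I_{F_{j-1}}$ at the closed point of the section $y_j$. In the local ring of $\overline Z_O$ at the closed point of the section $(y_{j-1},y_j)$, define
$$
g=q^*f\quad\text{if }d'=0,\qquad g=(q^*f-p^*f)/s\quad\text{if }d'>0.
$$
In the second case the sections $y_{j-1}$ and $y_j$ have the same closed point, so $p^*f$ is defined and $g$ is regular.

The subscheme defined by $p^*I_{F_{j-2}}$ is flat over $O$, because $p$ is flat. Its generic fiber is reduced, and consists of edges $x\to y$ with $x\in F_{j-2}$. Both ends of such an edge lie in $F_{j-1}$, and $s$ does not vanish at it. Thus $g$ vanishes on the generic fiber. By flatness, $g\in p^*I_{F_{j-2}}$.

We now evaluate $g$ on the section $(y_{j-1},y_j)$. If $d'>0$ we have $f(y_{j-1})=0$, so in both cases $v(f(y_j))-d'\ge c'_v(y_{j-1},F_{j-2})$. This proves \eqref{step}.

Summing \eqref{step} over $j$ gives $c_v(y_r,F_{r-1})\ge\sum_jd'_v(y_{j-1},y_j)$. Multiply by $v\cdot H_z$, sum over $v$, and apply \eqref{edgerate}.
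\end{proof}

\begin{corollary}\label{polynomial}
$(1)$ For every $n$, the inequality \eqref{growth} holds when $N\gg0$. In particular, $|B(n)|\le b_{k(n)}$.

\smallskip\noindent
$(2)$ If $N\gg0$, then $H_x^2=H_y^2$ for every edge $x\to y$. Hence the reverse of every edge is an edge.
\end{corollary}

\begin{proof}
(1) Apply Proposition~\ref{additive} to a geodesic from $x_0$ to $u$, with $z=u$. Every vertex $y$ of this geodesic satisfies $H_y^2\ge H_u^2$, and so $H_y\cdot H_u\ge H_u^2$ by \eqref{hodge}. This gives \eqref{hyp}.

(2) The ratio $\lambda=H_x^2/H_y^2$ is the same for all edges, and is a quotient of two positive integers at most $c$. So $\lambda=1$ or $\lambda\ge1+1/c$. By \eqref{degrees}, the end point of a path of length $n$ from $x_0$ has at least $\lambda^n$ conjugates over $x_0$, all in $B(n)$. Hence $\lambda^n\le b_{k(n)}$. Choosing $n$ in terms of $t$ so that $(1+1/c)^n>b_{k(n)}$, we get $\lambda=1$.
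\end{proof}

\subsection{Boundedness of the diameter}
The local part of the next proof is the classical inequality between the conductor and the $\delta$-invariant of a curve singularity \cite[Chapter~IV, no.~11]{Ser}.

\begin{lemma}\label{upperbound}
Let $F$ be a finite set of generic points with $48|F|\le\sqrt N$. Then
$$
\sum_{u\in F}\Cond(u,F\setminus\{u\})\cdot H_{x_0}\le4\sum_{u\in F}H_u\cdot H_{x_0}.
$$
\end{lemma}

\begin{proof}
For a general $w\in W$, the points $u(w)$ are distinct smooth points of $X$. They lie outside a fixed effective $\Q$-divisor in the class $4K-H$. By Lemma~\ref{seshadri}, every curve $C$ through one of them satisfies
$$
K\cdot C\ge\tfrac14H\cdot C\ge3\sum_{u\in F}\mult_{u(w)}C.
$$
On the blow-up of $S$ at these points, with exceptional curves $e_u$, the divisor $K-2\sum e_u$ is therefore nef and big. By Kawamata--Viehweg vanishing, $|2K|$ separates the points. So there are $|F|$ sections $s_i$ of $2K$ such that $\det(u^*s_i)$ is a non-zero section of $2\sum u^*K$.

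Fix $v$, and put $O=\O_{W,v}$ and $c_u=c_v(u,F\setminus\{u\})$. Let $\mathcal A\subset O^F$ be the coordinate ring of the union of the graphs over $O$, and let $\delta$ be its colength. After trivializing $2K$ near the centers of $v$, the vectors $(u^*s_i)_{u\in F}$ lie in $\mathcal A$. Hence $v(\det(u^*s_i))\ge\delta$. Since $H-K$ is nef, it remains to show that $\sum c_u\le2\delta$.

The lattice $\mathcal A$ meets the $u$-th coordinate axis in $\mathfrak m_v^{c_u}$. So the dual lattice $\mathcal A^*$, for the standard pairing, projects onto $\mathfrak m_v^{-c_u}$ in the $u$-th coordinate. As the residue field is infinite, some $\omega\in\mathcal A^*$ has $v(\omega_u)=-c_u$ for all $u$. Since $\mathcal A$ is a ring, $\omega\mathcal A\subset\mathcal A^*$. Comparing determinants gives $\delta-\sum c_u\ge-\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{finiteness}]
Put $r=8t$. Choose $i$, depending only on $t$, with $2^i>b_{k(3ri)}$. We take $N$ so large that Proposition~\ref{additive} and Corollary~\ref{polynomial} hold for $n\le3ri$, and that Lemma~\ref{upperbound} applies to all subsets of $B(3ri)$.

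Suppose that there is a geodesic $y_0\to\dots\to y_r$, and let $\mathcal P$ be its orbit under $\Aut(\K/\C)$. The number of paths in $\mathcal P$ with a prescribed $j$-th vertex is the degree of the compositum of $y_0,\dots,y_r$ over $y_j(\C(X))$. By Corollary~\ref{polynomial}~(2), this number $D$ is independent of $j$.

Put $h(n)=\sum_{x\in B(n)}H_x\cdot H_{x_0}$. Let $0\le n\le3r(i-1)$ and $F=B(n+3r)$. Consider the paths in $\mathcal P$ that end in $B(n+r)$. Since the graph is symmetric, they include every path in $\mathcal P$ that meets $B(n)$. If such a path runs from $y$ to $u$, then $B(y,r-1)\subset F\setminus\{u\}$. Summing Proposition~\ref{additive} over these paths, with $z=x_0$, gives
$$
2tD\sum_{u\in F}\Cond(u,F\setminus\{u\})\cdot H_{x_0}\ge2rD\,h(n).
$$
By Lemma~\ref{upperbound}, the left side is at most $8tD\,h(n+3r)$. Therefore $h(n+3r)\ge2h(n)$, and $h(3ri)\ge2^i\kappa$. This contradicts \eqref{growth}.

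So there is no geodesic of length $r$, and $B=B(8t)$ is the connected component of $x_0$. Since $t\ge60$,
$$
2\le|B|\le b_{k(8t)}\le2000\,(42t^2\,2^{10t})^4\le2^{50t}.
$$

Let $\mathbb L\subset\C(X)$ be the subfield on which all $x\in B$ agree. For $f\in\C(X)$, consider the polynomial $\prod_{x\in B}(U-x(f))$. It is fixed by every $\gamma\in\Aut(\K/\C)$ with $\gamma x_0\in B$, because such a $\gamma$ preserves $B$. Its coefficients therefore lie in $\C(X)$, and in fact in $\mathbb L$. Hence $[\C(X):\mathbb L]\le|B|$. Equality holds, since $B$ consists of distinct $\mathbb L$-embeddings.

Let $T$ be a smooth projective model of $\mathbb L$, and let $\pi$ be the induced map. We have $Z=Z_u$ for some $u\in B$, so $\pi\circ p_1=\pi\circ p_2$ on $Z$.
\end{proof}

\section{Surfaces of small slope}
\label{sec:covers}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
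Take $N$ large enough for Theorems~\ref{existence} and \ref{finiteness}, and assume that (i) fails. By Lemma~\ref{polexists}, there is an $N$-polarization. The two theorems give a $t$-big correspondence $Z=Z_u$ and a map $\pi$ with $2\le\deg\pi\le2^{50t}$ and $\pi\circ x_0=\pi\circ u$.

Let $v\subset W$ be a curve not contracted by $x_0$, with $d=d_v(x_0,u)>0$. At the generic point of $x_0(v)$, the surface $X$ is smooth and $\pi$ is a morphism. Let $J$ be the Jacobian matrix of $\pi$ at $x_0$ in \'etale coordinates. Taylor's formula gives $J(u-x_0)\equiv0$ modulo $\mathfrak m_v^{2d}$. Multiplying by the adjugate of $J$, we get $v(\det J)\ge d$.

Hence $x_{0*}R_{x_0,u}\le(\deg x_0)R_\pi$. The class $tR_{x_0,u}-H_{x_0}$ is big, and so is its pushforward by $x_0$. Therefore $tR_\pi-H$ is big, and so is $tR_\pi-K$.
\end{proof}

\subsection{Surfaces of bounded Picard number}

\begin{corollary}\label{picard}
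Let $0<\varepsilon\le1$ and $\rho\ge1$, and let $N$ be as in Theorem~\ref{main}. There is a number $M=M(\varepsilon,\rho)$ with the following property. If $S$ is a minimal surface of general type with $K_S^2\le(6-\varepsilon)\chi$ and Picard number at most $\rho$, then either $S$ carries a non-zero nef effective divisor of degree at most $M$, or Theorem~\ref{main}~$(\mathrm{ii})$ holds. If $\rho=1$, the latter holds whenever $K_S^2>N^2$.
\end{corollary}

\begin{proof}
If $\rho=1$, every curve has degree at least $(K_S^2)^{1/2}$. Thus $\ell(S)\le(K_S^2)^{1/2}$, which gives the last assertion.

In general, consider a sequence of surfaces of Picard number at most $\rho$ in which the least degree of a non-zero nef effective divisor tends to infinity. Then $K_S^2\to\infty$. It suffices to show that $\ell(S)<K_S^2/N$ for some member of the sequence.

Curves of bounded degree have bounded intersection numbers, by adjunction and the Hodge index theorem. A set of at most $\rho$ such curves is eventually negative definite, since otherwise it would support a non-zero nef effective divisor of bounded degree. In particular, there are eventually fewer than $\rho$ of them. After passing to a subsequence, we thus have curves $\Gamma_1,\dots,\Gamma_s$ with constant degrees and constant negative definite intersection matrix, while the least degree of any other curve tends to infinity.

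Let $D$ be the effective $\Q$-linear combination of the $\Gamma_j$ with $D\cdot\Gamma_j=-N-1$ for all $j$. For every other curve $C$, adjunction and the Hodge index theorem give
$$
D\cdot C\le\frac{(K_S\cdot D)(K_S\cdot C)}{K_S^2}
+\Bigl(\frac{(K_S\cdot D)^2}{K_S^2}-D^2\Bigr)^{1/2}
\Bigl(\frac{(K_S\cdot C)^2}{K_S^2}+K_S\cdot C+2\Bigr)^{1/2}.
$$
The right side is $o(K_S\cdot C)$, uniformly in $C$. So eventually $(K_S-D)\cdot C\ge N+1$ for every curve $C\subset S$. This gives $(N+1)\ell(S)\le(K_S-D)\cdot K_S\le K_S^2$.
\end{proof}

\subsection{Examples}

\begin{example}\label{examples}
(1) Let $S$ be a cyclic cover of $\P^2$ of degree $d\ge2$, branched along a smooth curve of degree $dn$. Then $K_S$ is the pullback of $\O((d-1)n-3)$. As $n\to\infty$,
$$
\frac{\ell(S)}{K_S^2}\to0,\qquad
\frac{K_S^2}{\chi}\to\frac{12(d-1)}{2d-1}=6-\frac{6}{2d-1}.
$$
So alternative (ii) is needed at slopes arbitrarily close to $6$.

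\smallskip\noindent
(2) Let $S\subset\P^3$ be a very general surface of degree $n\ge5$. Then
$$
K_S^2=n(n-4)^2<n(n^2-6n+11)=6\chi,\qquad \ell(S)\le K_S^2/(n-4).
$$
We recall the standard argument that a dominant rational map $\pi\colon S\dashrightarrow T$ of degree at least $2$ has degree at least $n-2$. The transcendental Hodge structure of $S$ is simple. So if $p_g(T)>0$, all holomorphic $2$-forms on $S$ come from $T$, which contradicts the very ampleness of $K_S$. Hence $p_g(T)=0$, and the traces of all $2$-forms vanish. A general fiber of $\pi$ then imposes dependent conditions on $|\O(n-4)|$, and so it has at least $n-2$ points.

Letting $n\to\infty$ shows that the constant $6$ in Theorem~\ref{main} is optimal, even for Picard number one.
\end{example}

\subsection{Relation to the geography of surfaces}
For $\varepsilon=1$, Theorem~\ref{main} gives a geometric condition for an inequality of slope $5$, of the kind asked for in \cite{Eno}. Namely, there is an absolute constant $N_0$ such that $K_S^2>5\chi$ whenever $X$ contains no curve of degree at most $N_0$ and admits no dominant rational map of degree between $2$ and $N_0$ to a surface.

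Our proof does not produce a pencil in case (i), and we do not expect the bound on $\deg\pi$ to be sharp. Example~\ref{examples}~(1) suggests the following precise form.

\begin{question}\label{question}
Let $d\ge2$ and $\varepsilon>0$. Does every minimal surface of general type with
$$
K_S^2\le\Bigl(\frac{12d}{2d+1}-\varepsilon\Bigr)\chi
$$
have either a pencil of genus bounded in terms of $d$ and $\varepsilon$, or a dominant rational map of degree between $2$ and $d$ to a surface?
\end{question}

\end{document}
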